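\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\rk}{\operatorname{rk}}

\title[Curve counting via stable pairs in any dimension]{Curve counting via stable pairs on \\ Calabi-Yau manifolds of any dimension}
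\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct integral, deformation invariant virtual classes on moduli spaces of Le Potier stable pairs and of one dimensional stable sheaves on every smooth projective variety. On Calabi-Yau (CY) manifolds of any dimension at least four, the resulting invariants satisfy the genus zero Gopakumar-Vafa (GV) formula and the pair formula conjectured by Cao-Maulik-Toda and Cao-Toda for CY 4-folds. On CY 5-folds the full generating series is an infinite product, in which solid partitions replace the MacMahon function.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background on GV/PT formula on CY 4-folds}
Stable pairs $\oO_X\to F$ were introduced by Pandharipande-Thomas (PT) \cite{PT} to count curves on 3-folds. On a CY 4-fold they can be counted with the $\mathrm{DT}_4$ virtual classes of \cite{BJ,OT}. Cao-Maulik-Toda \cite{CMT2} conjectured that the generating series is
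\begin{align}\label{intro:CMT}
\prod_{\beta>0}\exp(yq^\beta)^{n_{0,\beta}(\gamma)}\cdot M(q^\beta)^{n_{1,\beta}},
\end{align}
where $M(q)$ is the MacMahon function and $n_{0,\beta}(\gamma)$, $n_{1,\beta}$ are the GV type invariants of Klemm-Pandharipande \cite{KP}. Following Katz \cite{Katz}, they also conjectured that $n_{0,\beta}(\gamma)$ counts one dimensional stable sheaves \cite{CMT1}. Cao-Toda \cite{CT} placed PT stability in a family of stability conditions $Z_t$, $t>0$, and conjectured that the first factor of (\ref{intro:CMT}) appears at the wall $t=1/(\omega\cdot\beta)$.

Recently Karpov-Thimm \cite{KT} proved the conjectures of \cite{CMT2} for pairs of Euler characteristic zero and one, and Bojko-Kuhn-Liu-Thimm \cite{BKLT} proved a general wall-crossing formula for $\mathrm{DT}_4$ invariants.

\subsection{Motivation in higher dimensions}
Let $X$ be a CY manifold of dimension $d\geqslant4$. For $\gamma_i\in H^*(X)$, its genus zero GV type invariants are defined from Gromov-Witten (GW) invariants by \cite{KP,PZ}
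\begin{align}\label{def:GV}
\sum_{\beta>0}\mathrm{GW}_{0,\beta}(\gamma_1,\ldots,\gamma_l)q^\beta
=\sum_{\beta>0}n_{0,\beta}(\gamma_1,\ldots,\gamma_l)\sum_{k\geqslant1}k^{l-3}q^{k\beta}.
\end{align}
The conjectures above were found by computing on an `ideal' CY 4-fold, where all curves move in families of the expected dimension. This heuristic makes sense for any $d$. For $d\geqslant5$, however, there has been no sheaf counting theory to which it could apply. The deformation complex of a pair has length growing with $d$, and neither \cite{BF,LT} nor \cite{BJ,OT} gives a virtual class. The purpose of this paper is to construct such a theory and to prove the formulae for it.

\subsection{Virtual classes for stable pairs}
Let $(X,\omega)$ be a polarized smooth projective variety of dimension $d\geqslant3$. Let $P^t_n(X,\beta)$ be the moduli space of $Z_t$-stable pairs with $([F],\chi(F))=(\beta,n)$, where $t>0$ is generic. Let $M_1(X,\beta)$ be the moduli space of one dimensional stable sheaves with $([F],\chi(F))=(\beta,1)$.

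\begin{thm}\emph{(Theorem \ref{thm:vir})}\label{intro:thm1}
For $M=P^t_n(X,\beta)$ or $M_1(X,\beta)$, there is a canonical deformation invariant class
\[
[M]^{\vir}\in A_*(M,\mathbb{Z}).
\]
If $M$ is smooth and parametrizes structure sheaves of smooth curves $C$, it is the Euler class of the bundle with fibres $H^1(N_{C/X})$.
\end{thm}

The construction needs no CY condition, no obstruction theory on $M$ and no orientation. The class may have components in several dimensions, which we denote by $[M]^{\vir}_k$. For $\gamma\in H^k(X,\mathbb{Z})$, let $\tau(\gamma)\in H^{k-2}(M,\mathbb{Z})$ be the primary insertion, obtained by integrating $\gamma$ over the universal one-cycle. For $\gamma\in H^{2d-4}(X,\mathbb{Z})$ and $n\geqslant0$ we put
\[
P^t_{n,\beta}(\gamma):=\int_{[P^t_n(X,\beta)]^{\vir}}\tau(\gamma)^n\in\mathbb{Z}.
\]
For $n=0$ we omit $\gamma$, and $P^t_{0,0}=1$.

\subsection{Main results}
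Suppose now that $X$ is CY and $d\geqslant4$.

\begin{thm}\emph{(Theorem \ref{thm:g0})}\label{intro:thm2}
For all $\beta>0$ and classes $\gamma_i$ with $\sum_i(\deg\gamma_i-2)=2(d-3)$, we have
\[
\int_{[M_1(X,\beta)]^{\vir}}\tau(\gamma_1)\cdots\tau(\gamma_l)=n_{0,\beta}(\gamma_1,\ldots,\gamma_l).
\]
\end{thm}

\begin{thm}\emph{(Theorem \ref{thm:wcf})}\label{intro:thm3}
For all generic $t>0$, $n\geqslant0$ and $\gamma\in H^{2d-4}(X,\mathbb{Z})$, we have
\begin{align}\label{main}
P^t_{n,\beta}(\gamma)=\sum_{\begin{subarray}{c}\beta_0+\beta_1+\cdots+\beta_n=\beta\\ \omega\cdot\beta_i>1/t,\ i=1,\ldots,n\end{subarray}}P^t_{0,\beta_0}\cdot\prod_{i=1}^n n_{0,\beta_i}(\gamma).
\end{align}
\end{thm}

In the Joyce-Song chamber $t=\frac{n}{\omega\cdot\beta}+0$ with $n\geqslant1$, only $\beta_0=0$ occurs. The invariants there are therefore determined by genus zero GW theory in every dimension.

Let $p_e(k)$ be the number of monomial ideals of colength $k$ in $e$ variables, and let $M_e(q)=\sum_kp_e(k)q^k$. Then $M_3$ is the MacMahon function, and $M_4=1+q+4q^2+10q^3+26q^4+\cdots$ counts solid partitions. In Section \ref{sec:g1} we define integers $e_\beta$, which virtually count embedded elliptic curves and do not depend on $t$.

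\begin{thm}\emph{(Theorem \ref{thm:g1})}\label{intro:thm4}
For $d=4,5$ and all generic $t>0$, we have $\sum_\beta P^t_{0,\beta}q^\beta=\prod_{\beta>0}M_{d-1}(q^\beta)^{e_\beta}$.
\end{thm}

Together these give the analogue of (\ref{intro:CMT}) for CY 5-folds, in every chamber:
\[
\sum_{n\geqslant0,\,\beta}\frac{P^t_{n,\beta}(\gamma)}{n!}y^nq^\beta
=\prod_{\omega\cdot\beta>1/t}\exp(yq^\beta)^{n_{0,\beta}(\gamma)}\cdot\prod_{\beta>0}M_4(q^\beta)^{e_\beta}.
\]

Three things are not proved here. We do not compare our classes with the usual ones for $d=3$ or with the $\mathrm{DT}_4$ classes for $d=4$, so the theorems are not statements about $\mathrm{DT}_4$ invariants. We do not identify $e_\beta$ with the genus one invariants that \cite{KP,PZ} extract from GW theory. Finally, we do not compute $P^t_{0,\beta}$ for $d\geqslant6$, where rational curves whose normal bundle has a positive summand can no longer be avoided.

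\subsection{Method and earlier work}
We write $X$ as a finite cover of $\PP^d$. To a cycle in $\PP^d$ we attach a thick curve containing it, and we let the cover of this thick curve vary freely. Such covers form a smooth stack, and $X$ gives a section of it. We define $[M]^{\vir}$ as the Gysin pull-back, along this section, of the ordinary fundamental cycle of the relative moduli space. Curves in the relative moduli space behave as in the ideal geometry.

The idea of deforming only a neighbourhood of a curve, in a way that depends on the curve, is due to Pardon \cite{Par}, who builds on Ionel-Parker \cite{IP}. Pardon and Karpov-Thimm \cite{KT} use it, in analytic families over simplicial complexes, to compare virtual classes that already exist. We give a global algebraic version and use it to define new ones. The dimension estimates of Section \ref{sec:ideal} follow theirs. The truncation to a thick curve is modelled on Drinfeld's argument for arc spaces \cite{Dri}, and the comparison of cones in Section \ref{sec:indep} on \cite{LT}. The expected contributions of rational and elliptic curves are those of the heuristic arguments in \cite{CMT2,CT}. Integrality of $n_{0,\beta}$ is known by \cite{IP}.

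\subsection{Notation and convention}
We work over $\mathbb{C}$, and CY means $K_X\cong\oO_X$. The degree of a curve in $X$ is its $\omega$-degree. Intersection theory on stacks is that of \cite{Kre}. Subvarieties are closed and integral.

\section{Definitions}

\subsection{Moduli spaces of $Z_t$-stable pairs}
For a sheaf $F$ of dimension at most one, put $\mu(F)=\chi(F)/(\omega\cdot[F])$. This is $\infty$ if $F$ is zero dimensional.

\begin{defi}\emph{(\cite{CT})}
A pair $s\colon\oO_X\to F$ with $F$ pure of dimension one is $Z_t$-stable if
\begin{enumerate}
\item[(i)] $\mu(F')<t$ for all $0\neq F'\subseteq F$, and
\item[(ii)] $\mu(F/F')>t$ for all $F'\subsetneq F$ containing the image of $s$.
\end{enumerate}
\end{defi}

Every chamber contains an irrational number, so we take $t>0$ irrational. For $t\gg0$ these are PT stable pairs. A stable pair has no non-trivial automorphisms, and $s\neq0$ if $F\neq0$. A pair with disconnected support is stable if and only if each of its summands is. By (ii),
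\begin{align}\label{chi}
\chi(F)\geqslant\chi(\operatorname{Im}s),\quad\text{with equality only if $s$ is surjective.}
\end{align}
A \emph{stable object} means either a $Z_t$-stable pair or a one dimensional stable sheaf with $\chi=1$. On the fibres of any projective morphism, stable objects of fixed degree and Euler characteristic have a moduli space which is projective over the base \cite{LP,He,Sim}.

\subsection{Chow varieties}
We write $\HC$ for Hilbert-Chow morphisms, and $[k]$ for multiplication of cycles by $k$. These morphisms may be defined only after seminormalization, which does not affect Chow groups. The insertions $\tau(\gamma)$ are pulled back from cohomology classes on the Chow variety of $X$, and they are additive under sums of cycles (see \cite{FM,Par}).

A one-cycle in $\PP^d$ has a Chow form, which is a form on the Grassmannian of linear subspaces of codimension two. A flat family of one dimensional sheaves, or a family of stable maps, over any base defines a morphism to the projective space of such forms \cite{KM}.

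\section{Virtual classes for stable objects}
Fix an integer $b\geqslant1$ and finitely many moduli spaces of stable objects of degree at most $b$. Write $\PP=\PP^d$.

\subsection{Projections and envelopes}
\begin{lem}\label{lem:proj}
For $m\gg0$, a general choice of $d+1$ sections of $\omega^m$ defines a finite flat morphism $\pi\colon X\to\PP$, with branch divisor $\Br$, such that
\begin{enumerate}
\item[(i)] no integral curve of degree at most $b$ is mapped into $\Br$;
\item[(ii)] $H^1(C',\pi^*\oO(1))=0$ for every one dimensional closed subscheme $C'\subset X$ of degree at most $b':=b\binom{b+d-1}{d-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
In (ii) we may take $C'$ pure. It is then contained in $V(I_C^{b'})$ for a reduced curve $C$ of degree at most $b'$. These schemes form a bounded family, so Serre vanishing applies.

For (i), let $k$ exceed the dimension of the Chow variety of curves of degree at most $b$, and let $\omega^m$ separate 1-jets at any $2k$ points. Fix distinct points $x_1,\ldots,x_k$. The condition that the $\pi(x_i)$ are distinct points of $\Br$ has codimension at least $k$. Indeed, a ramification point $y_i\neq x_i$ over $\pi(x_i)$ imposes $d+1$ conditions and has $d$ parameters, while $y_i=x_i$ imposes one condition. If $\pi(C)\subset\Br$, this condition holds for a general $k$-tuple of points of $C$. Counting triples $(C,(x_i),\pi)$ shows that such $\pi$ lie in a proper closed subset.
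\end{proof}

For $1\leqslant a\leqslant b$, let $S_a$ be the open subset of the projective space of forms of degree $ma$ which are not divisible by the Chow form of a curve in $\Br$. It contains the form of $\pi_*\Gamma$ for every cycle $\Gamma$ of degree $a$ on $X$. The multiplication maps $S_{a_1}\times\cdots\times S_{a_k}\to S_{a_1+\cdots+a_k}$ are finite.

\begin{lem}\label{lem:env}
Let $S$ be quasi-projective, and let $W\subset\PP\times S$ be a closed subscheme whose fibres meet $\Br$ in finite sets. Then $W$ lies in a flat family $D\to S$ of complete intersection curves whose fibres meet $\Br$ in finite sets.
\end{lem}
\begin{proof}
Choose sections generating an ample twist of $I_W$. Take successively $d-1$ general combinations of them, with coefficients in $H^0(\PP,\oO(r))$ for some $r>\dim S$. Vanishing on a given positive dimensional subvariety of $\Br\times\{s\}$ imposes at least $r+1$ conditions. So each step lowers the dimension of the intersection with $\Br$ in every fibre. After $d-1$ steps this intersection is finite. As $\Br$ is ample, the fibres are curves.
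\end{proof}

Let $\mathcal{I}_a\subset\oO_{\PP\times S_a}$ be the ideal of the union of the supports of all cycles with form in $S_a$. The direct images under $\pi$ of our stable sheaves, and of the sheaves underlying our pairs, lie in a finite type open substack $\mathcal{W}$ of the stack of one dimensional sheaves on $\PP$. Choose $K>b$ so large that, for each $a$, the ideal $\mathcal{I}_a^K$
\begin{itemize}
\item annihilates every family in $\mathcal{W}$ with Chow form in $S_a$,
\item vanishes on every family of genus zero stable maps to $\PP$ with Chow form in $S_a$, and
\item pulls back into the Fitting ideals of the universal sheaves of our moduli spaces.
\end{itemize}
Using Lemma \ref{lem:env}, choose inductively a family $D_a\to S_a$ which contains $V(\mathcal{I}_a^K)$ and the scheme theoretic images of $D_{a'}\times S_{a-a'}$ for all $a'<a$. We call $D_a$ an \emph{envelope}. The index $a$ is often omitted.

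\subsection{The stack of covers}
A \emph{cover} of a one dimensional Noetherian scheme $D$ is a finite flat local complete intersection morphism $Z\to D$ of degree $\deg\pi$ which is \'etale outside a finite set. The complex $\mathbb{L}^\vee_{Z/D}$ is perfect in degrees $[0,1]$ and has finite support. Hence $\mathrm{Ext}^2(\mathbb{L}_{Z/D},-)=0$, and by \cite{Ill}
\begin{align}\label{ext}
\text{every cover extends over every nilpotent thickening of $D$.}
\end{align}
Let $\fB\to S$ be the stack of covers of the fibres of $D\to S$. It is open in the algebraic stack of locally free sheaves of commutative algebras, and it is smooth by (\ref{ext}). Since $Z$ is Cohen-Macaulay, $\mathbb{L}^\vee_{Z/D}=\mathcal{T}^1[-1]$ for a sheaf $\mathcal{T}^1$ of finite length. So $\fB$ is Deligne-Mumford, with relative tangent space $H^0(\mathcal{T}^1)$.

If $D\subset D'$ are two such families, restriction of covers is a smooth morphism. Indeed, for a surjection $A'\to A$ of Artin rings, compatible covers of $D'_A$ and $D_{A'}$ glue over the union, and (\ref{ext}) extends the result to $D'_{A'}$.

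The covers $\pi^{-1}(D_s)\to D_s$ define a section
\[
\sigma\colon S\to\fB,\qquad N:=\sigma^*T_{\fB/S}.
\]
We replace $\fB$ by a connected quasi-compact neighbourhood of $\sigma$, which we shrink freely. The section has a Gysin map $\sigma^!$, which lowers dimension by $\rk N$. For a variety $V$ over $\fB$ we put
\[
r(V):=\dim V-\rk N .
\]

On a cover $Z$, degrees are measured by $\frac1m\oO_\PP(1)$. Let $M$ be one of our moduli spaces, taken over all classes of degree $a$. Its \emph{thickening} $\fM\to\fB_a$ parametrizes a point $s\in S_a$, a cover $Z\to D_s$, and a stable object on $Z$ of the same type whose direct image has Chow form $s$. In the same way we define $\fK\to\fB_a$ using genus zero stable maps to $Z$, and $\fC\to\fB_a$ using one-cycles on $Z$. All three are proper over $\fB_a$. By the choice of $K$, their pull-backs along $\sigma$ are $M$, the space of stable maps to $X$, and the Chow variety of $X$.

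\begin{defi}
The virtual class is $[M]^{\vir}:=\sigma^![\fM]\in A_*(M,\mathbb{Z})$, where $[\fM]$ is the fundamental cycle.
\end{defi}

\subsection{Local structure}
\begin{lem}\label{lem:local}
After shrinking $\fB$, the following holds at every closed point of $\fM$, $\fK$ or $\fC$. Let $C$ be the reduced support of the cycle. There is a family $\fY\to B=\operatorname{Spf}\mathbb{C}[[b_1,\ldots,b_{\rk N}]]$ of smooth $d$-dimensional formal schemes along $C$, with closed fibre $Y$, such that:
\begin{enumerate}
\item[(i)] The completion of $\fM$ (resp.\ $\fK$) is the space of deformations of the object (resp.\ map) in the fibres of $\fY\to B$. At a point over $\sigma$ we may take $Y=\widehat{X}_C$, and the preimage of $\sigma$ is then the fibre over $0\in B$.
\item[(ii)] The Kodaira-Spencer map $T_0B\to H^1(T_Y/I_C^{b+1}T_Y)$ is surjective.
\item[(iii)] The components of $C$ have integral degree. If $X$ is CY, then $K_Y$ has degree zero on each of them.
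\end{enumerate}
\end{lem}
\begin{proof}
Consider the following conditions on a point:
\begin{itemize}
\item $Z$ has embedding dimension at most $d$ along $C$;
\item $H^1(C',\oO_\PP(1))=0$ for $C'=V(I_C^{b+1})\subset Z$;
\item the components of $C$ have integral degree and, if $X$ is CY, $\det\mathbb{L}_{Z/D}\otimes K_\PP$ has degree zero on them;
\item in the case of $\fM$, the direct image of the sheaf lies in $\mathcal{W}$.
\end{itemize}
These conditions are constructible, and they hold at every point which specializes to a point over $\sigma$. For the second, a flat limit of $C'$ is a subscheme of $X$ of degree at most $b'$, so Lemma \ref{lem:proj}(ii) and semicontinuity apply. For the third, specialize each component to a cycle on $X$. The other two are open. By properness, all four hold over a neighbourhood of $\sigma$.

Let $B$ be the completion at $Z$ of the fibre of $\fB\to S$, and let $\widehat{\PP}$ be the completion of $\PP$ along $D_s$. By (\ref{ext}), the universal cover of $D_s\times B$ extends to $\widehat{\PP}\times B$. Over $\sigma$ we can prescribe the extension at $0\in B$ to be $X$. Restricting the extension to the nearby curves $D_{s'}$ gives a morphism $\widehat{S}\times B\to\widehat{\fB}$ over $\widehat{S}$. It is an isomorphism on closed fibres, hence an isomorphism.

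Let $\fY$ be the completion of the extension along $C$. Since $K\geqslant2$, the schemes $Y$ and $Z$ have the same Zariski tangent spaces along $C$, so $Y$ is smooth. A deformation of the object or map in $\fY$ has a Chow form $s'$, and it lives over $D_{s'}$ by the choice of $K$. This proves (i).

Statement (iii) holds since $K_Y$ restricts to $\det\mathbb{L}_{Z/D}\otimes K_\PP$. For (ii), the map in question is the composition of $H^0(\mathcal{T}^1)\twoheadrightarrow H^0(\mathcal{T}^1|_{C'})$ with the first arrow of the exact sequence
\[
H^0(\mathcal{T}^1|_{C'})\to H^1(C',T_Y)\to H^1(C',T_\PP).
\]
The last group vanishes by the Euler sequence.
\end{proof}

\subsection{Independence of choices}\label{sec:indep}
Write $[\fM]=\sum m_i[W_i]$ and put $\fc=\sum m_i[C_{M\cap W_i}W_i]$. This is a cycle on $N|_M$, and $[M]^{\vir}=0^!\fc$. Its formation commutes with completion at closed points.

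Let $\mathcal{J}$ be the Fitting ideal of the universal sheaf, let $p\colon X\times M\to M$ be the projection, and put
\[
\Ob=R^1p_*(T_X/\mathcal{J}T_X).
\]
This sheaf commutes with base change. The connecting map used in Lemma \ref{lem:local}(ii) gives a homomorphism $\kappa\colon N|_M\to\Ob$. It is surjective, because on each fibre $\mathcal{J}$ contains $I_C^b$ at the generic points of $C$.

The same definitions make sense at a point of $M$ for any deformation $\fY\to B$ of $\widehat{X}_C$ over a power series ring with maximal ideal $\mathfrak{b}$. Let $R$ be the deformation ring of the object in this family. We get a map $\kappa_R\colon T_0B\otimes R\to\Ob_R$, with reduction $\kappa$ modulo $\mathfrak{b}$, and a cycle $\fc$ on $T_0B\times\operatorname{Spec}R/\mathfrak{b}$.

\begin{lem}\label{lem:stable}
Suppose that $B=B_1\times B_2$ and that $\kappa$ is surjective on $T_0B_1$. Let $\fc_1$ be the cycle defined by the family over $B_1$. Then $\fc=u^*\fc_1$ for every $R/\mathfrak{b}$-linear projection $u$ from $T_0B\otimes R/\mathfrak{b}$ onto $T_0B_1\otimes R/\mathfrak{b}$ with $\kappa u=\kappa$. The same holds for projections defined after a flat base change of $R/\mathfrak{b}$.
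\end{lem}
\begin{proof}
An element $v\in\ker\kappa_R$ defines a first order deformation of $\fY_R$, to which the inclusion of $V(\mathcal{J})$ extends. The universal object is supported on $V(\mathcal{J})$, so it extends too. Thus there is a derivation $\partial_v$ of $R$ with $\partial_v(b_i)=v_i$.

Derivations preserve minimal primes \cite{Sei}. For an irreducible component $W$ of $\operatorname{Spec}R$, the derivation $\partial_v$ therefore induces a derivation of degree $-1$ on $\operatorname{gr}_{\mathfrak{b}}\oO_W$. This is infinitesimal translation by $v$. By Nakayama's lemma $\kappa_R$ is surjective, so $\ker\kappa_R\to\ker\kappa$ is surjective. It follows that the normal cone $C_W$ is invariant under translation by $\ker\kappa$. This property is preserved by flat base change.

Let $x_j$ be the coordinates of $B_2$. Since $\kappa_R$ is surjective on $T_0B_1$, there are derivations $\partial_j$ of $R$ with $\partial_j(x_k)=\delta_{jk}$. By Zariski's lemma \cite[Theorem 2]{Lip}, $R\cong(R/(x))[[x]]$. So $W\mapsto W_1=W\cap\{x=0\}$ is a bijection on irreducible components which preserves multiplicities.

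Translation invariance gives $C_W=u^{-1}(C_W\cap T_0B_1)$. In particular, the initial forms of the $x_j$ are a regular sequence on $C_W$. Hence $C_W\cap T_0B_1=C_{W_1}$.
\end{proof}

\begin{thm}\label{thm:vir}
\begin{enumerate}
\item[(i)] The class $[M]^{\vir}$ does not depend on $b$, $\pi$, $K$ or $D$.
\item[(ii)] Let $\mathcal{X}\to T$ be a smooth polarized projective family over a smooth curve. Zariski locally on $T$, there is a class on the relative moduli space whose Gysin restriction to each fibre is the virtual class.
\item[(iii)] If $M$ is smooth and parametrizes structure sheaves of smooth curves $C$, then $[M]^{\vir}$ is the Euler class of the bundle with fibres $H^1(N_{C/X})$.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Let $(N_i,\kappa_i,\fc_i)$, $i=1,2$, come from two choices. Let $M'\to M$ be a torsor under a vector bundle with $M'$ affine \cite{Jou}. On $M'$, choose projections $u_i\colon N_1\oplus N_2\to N_i$ with $\kappa_iu_i=\kappa_1+\kappa_2$. It suffices to prove the equality of cycles $u_1^*\fc_1=u_2^*\fc_2$, which can be checked after completion at closed points.

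Lemma \ref{lem:local} gives two deformations of $\widehat{X}_C$, over $B_1$ and $B_2$. As $H^2(\widehat{X}_C,T_X)=0$, they extend from the union of the two axes to a deformation over $B_1\times B_2$. By Lemma \ref{lem:stable}, both sides equal the cycle $\fc$ of this deformation. Note that the construction and this proof only use $D$ over a neighbourhood of the Chow forms coming from $X$.

(ii) Fix $o\in T$. For $m\gg0$, a projection $\pi_o$ extends to the nearby fibres and satisfies Lemma \ref{lem:proj} there. Choose $K$ for the whole family, and $S$, $D$ for $\pi_o$. The points $(s,z)$ for which $\pi_z^{-1}(D_s)\to D_s$ is a cover form an open set $U\subset S\times T$ containing $S\times\{o\}$. After shrinking $T$, it contains the image of the relative moduli space. We obtain a section $\sigma_T$ of $\fB\times T$ over $U$. The class $\sigma_T^![\fM\times T]$ has the required property, since Gysin maps commute.

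(iii) By Lemma \ref{lem:local}(ii), $T_0B$ surjects onto $H^1(N_{C/X})$. So $\fM$ is smooth along $M$, and $\kappa$ identifies the cokernel of $T_{\fM}|_M\to N$ with the stated bundle. The excess intersection formula gives the result.
\end{proof}

\section{The ideal geometry}\label{sec:ideal}
From now on $X$ is CY and $d\geqslant4$.

\subsection{Dimension estimates}
We call $C\subset Y$ \emph{ordinary rational} if it is a smooth rational curve with normal bundle $\oO^{d-3}\oplus\oO(-1)^2$. We call it \emph{ordinary elliptic} if it is smooth of genus one and its normal bundle is a sum of degree zero line bundles which are $\mathbb{Z}$-linearly independent in $\operatorname{Pic}C$.

In both cases $H^1(T_C\otimes\operatorname{Sym}^jN_C^\vee)=0$ for $j\geqslant1$, and $H^1(N_C\otimes\operatorname{Sym}^jN_C^\vee)=0$ for $j\geqslant2$. By Grauert's criterion \cite{Gra},
\begin{align}\label{linear}
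\text{$Y$ is the completion of the total space of $N_C$ along its zero section.}
\end{align}

\begin{prop}\label{prop:dim}
Let $V\subset\fC$ be a subvariety whose very general cycle has connected support $C$.
\begin{enumerate}
\item[(i)] We have $r(V)\leqslant d-3$, with equality only if $C$ is ordinary rational.
\item[(ii)] If $r(V)\geqslant0$ and $C$ has a non-rational component, then $C$ is ordinary elliptic.
\item[(iii)] If $r(V)\geqslant0$, $d\leqslant5$ and all components of $C$ are rational, then $C$ is a nodal tree. Moreover $N_C$ has no summand of positive degree on any component.
\end{enumerate}
\end{prop}
\begin{proof}
Let the normalization of $C$ have components $C_1,\ldots,C_c$ of genera $g_i$. A \emph{pinching} of a curve collapses a subscheme of length two to a point, and lowers $\chi(\oO)$ by one. Suppose that the normalization map factors through a curve $C'$ obtained by $j$ pinchings, which depend on $p$ parameters. Near a very general point of $V$, these data vary in a family.

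Let $\mathcal{D}$ be the space of deformations of $C'$ as a pinched curve, together with its map to the fibres of $\fY\to B$. The obstruction to extending the map lies in $H^1(C',T_Y)$, which is a quotient of $H^1(C,T_Y)$. By Lemma \ref{lem:local}(ii) it can be cancelled by moving in $B$. So $\mathcal{D}$ is smooth over the deformations of the pinched curve, of relative dimension $\rk N+\chi(C',T_Y)$. The completion of $V$ maps to $\mathcal{D}$ without contracting any arc. By Lemma \ref{lem:local}(iii) and Riemann-Roch,
\[
r(V)\leqslant(d-3)\sum_i(1-g_i)-jd+p .
\]
Identify $c-1$ pairs of points so that $C'$ is connected. Then $p\leqslant2(c-1)$, and
\begin{align}\label{bound}
r(V)\leqslant(d-3)\Big(1-\sum_ig_i\Big)-(c-1).
\end{align}
If $C'$ is not nodal, two of the chosen points coincide and the bound drops by one. If $C'$ is nodal and $C'\neq C$, the map to $C$ factors through a further pinching. This has at most two parameters, so the bound drops by $d-2$ and becomes negative. It follows that $C=C'$ is smooth rational in the equality case of (i), and smooth elliptic in (ii). In (iii) it is a nodal tree with $c\leqslant3$.

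Suppose now that $C=C'$ is nodal. We claim that $\mathcal{D}$ is smooth over the deformation space of $(C_i,N_C|_{C_i})$. Take a class in $H^1(I_CT_Y/I_C^2T_Y)=H^1(N_C^\vee\otimes T_Y)$. By Lemma \ref{lem:local}(ii), some vector in $T_0B$ induces it modulo $I_C^2T_Y$. In this direction $C$ deforms trivially, and $N_C$ deforms by the image of the class in $H^1(\mathcal{E}nd\,N_C)$. The maps
\[
H^1(N_C^\vee\otimes T_Y)\to H^1(\mathcal{E}nd\,N_C)\to H^1(\mathcal{E}nd\,N_C|_{C_i})
\]
are surjective, which proves the claim.

If $C_i$ is rational, the splitting type of $N_C|_{C_i}$ is constant near our point of $V$. So (\ref{bound}) drops by $h^1(\mathcal{E}nd\,N_C|_{C_i})$. Equality in (i) therefore forces $N_C$ to be balanced, which proves (i).

In (iii), if $C_i$ contains $\nu\leqslant c-1$ nodes, then $N_C|_{C_i}$ has degree $\nu-2$. A positive summand would give
\[
h^1(\mathcal{E}nd\,N_C|_{C_i})\geqslant h^1(N_C|_{C_i}(-1))\geqslant3-\nu\geqslant4-c.
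\]
Then $r(V)\leqslant d-6<0$, a contradiction.

In (ii), $V$ has the same dimension as $\mathcal{D}$. So $(C,N_C)$ is a very general elliptic curve with a bundle of degree zero, and $C$ is ordinary.
\end{proof}

\subsection{Tuples and a vanishing lemma}
Let $\fM_i\to\fB_{a_i}$, $1\leqslant i\leqslant k$, be thickened spaces of objects or of cycles, with $a=\sum a_i\leqslant b$. In degree zero all spaces are a point. By the choice of envelopes, restriction of covers defines a morphism of smooth stacks
\[
\rho\colon\fB':=\fB_a\times_{S_a}\prod_iS_{a_i}\to\prod_i\fB_{a_i}.
\]
It is compatible with the sections $\sigma$, and each of its components is smooth. The \emph{tuple space} $\fT$ is the pull-back of $\prod\fM_i$ along $\rho$. It parametrizes $k$ objects or cycles on one cover, and the sum of their cycles defines a proper map $\fT\to\fC$. The local description in Lemma \ref{lem:local}(i) applies to tuples of objects. Functoriality of Gysin maps gives
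\begin{align}\label{product}
\sigma^!\rho^!(\alpha_1\times\cdots\times\alpha_k)=\sigma^!\alpha_1\times\cdots\times\sigma^!\alpha_k .
\end{align}

For a variety $V$ proper over $\fB$ or $\fB'$, let $V^\sigma$ be the preimage of $\sigma$. It is compact.

\begin{lem}\label{lem:vanish}
Let $V\subset\fT$ be a subvariety, and let $V_i$ be the closure of its image in $\fM_i$. If $\theta\in H^j(V_i^\sigma)$ with $j>2r(V_i)$, then $\theta\cap\sigma^![V]=0$ in $H_*(V^\sigma)$. In particular, $\sigma^![V]$ vanishes in homology if $r(V_i)<0$.
\end{lem}
\begin{proof}
Let $N_i$ be the bundle $N$ for $\fB_{a_i}$. The surjection $N\to N_i$ maps the normal cone of $V^\sigma$ in $V$ into the normal cone of $V_i^\sigma$ in $V_i$. The latter has dimension $\rk N_i+r(V_i)$. A general real algebraic section of $N_i$ therefore meets it over a compact semialgebraic set $A$ of real dimension at most $2r(V_i)$.

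Lift this section to a continuous section of $N$ on $V^\sigma$, and use the lift to compute $\sigma^![V]$. The class then comes from the preimage of any neighbourhood of $A$. But $\theta$ vanishes on a small neighbourhood of $A$.
\end{proof}

\begin{cor}\label{cor:vanish}
Let $V\subset\fC$ be a subvariety whose very general cycle has support $C$, and let $\gamma\in H^{2d-4}(X)$.
\begin{enumerate}
\item[(i)] If $\tau(\gamma)^n\cap\sigma^![V]\neq0$ in rational homology, then at least $n$ connected components of $C$ are ordinary rational.
\item[(ii)] If $\sigma^![V]\neq0$ in rational homology, then a connected component of $C$ which contains a non-rational curve is ordinary elliptic. If also $d\leqslant5$, the other connected components are trees as in Proposition \ref{prop:dim}(iii).
\end{enumerate}
\end{cor}
\begin{proof}
Decomposing the general cycle into connected pieces gives a subvariety of a tuple space of cycles which is finite over $V$. On it $\tau(\gamma)=\sum\tau_i$, where $\tau_i$ has degree $2(d-3)$ and comes from the $i$-th piece. By Lemma \ref{lem:vanish} and Proposition \ref{prop:dim}(i), $\tau_i^2$ annihilates the class. So does $\tau_i$, unless the $i$-th piece is supported on an ordinary rational curve. This proves (i). In (ii) every piece has $r(V_i)\geqslant0$, so Proposition \ref{prop:dim} applies.
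\end{proof}

\section{Genus zero GV formula}
For an ordinary rational curve $C$, we have $H^1(N_C)=0$. Its deformations in $\fY$ are thus smooth over $B$, of relative dimension $d-3$. Let $\mathsf{R}\subset\fC$ be the closure of the locus of ordinary rational curves with multiplicity one. Let $R_\beta$ be the part of $\sigma^![\mathsf{R}]$ in class $\beta$. It is a cycle class of dimension $d-3$ on the Chow variety of $X$.

\begin{thm}\label{thm:g0}
We have
\[
\HC_*[M_1(X,\beta)]^{\vir}_{d-3}=R_\beta,\qquad
\HC_*[\overline{M}_{0,0}(X,\beta)]^{\vir}=\sum_{k\beta'=\beta}k^{-3}\,[k]_*R_{\beta'},
\]
the second with rational coefficients. In particular, Theorem \ref{intro:thm2} holds.
\end{thm}
\begin{proof}
A stable sheaf has connected support. By Proposition \ref{prop:dim}(i), a component of $\fM$ with $r=d-3$ has zero push-forward to $\fC$ unless its general sheaf is supported on an ordinary rational curve $C$. By (\ref{linear}), the ideal of $C$ is generated by global functions. These annihilate a simple sheaf supported on $C$. So the sheaf is a stable bundle on $C$, and it equals $\oO_C$ since $\chi=1$. Near $\oO_C$, the space $\fM$ is the relative Hilbert scheme, which is smooth. This proves the first identity.

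For the second, let $\fK_\PP$ be the smooth stack of a genus zero stable map $\Sigma\to\PP$ with Chow form $s\in S$, together with a cover $Z\to D_s$ in $\fB$. Over it, $\fK$ is the space of sections $f$ of $Z\times_{D_s}\Sigma\to\Sigma$. It has the relative obstruction theory dual to $\mathbf{R}\Gamma(\Sigma,f^*\mathbb{L}^\vee_{Z/D})$. The degree two cohomology of this complex is $H^1(\Sigma,f^*\mathcal{T}^1)$. This vanishes, since $f^*\mathcal{T}^1$ is globally generated and $\Sigma$ has genus zero. So the obstruction theory is perfect, and virtual pull-back defines a class $[\fK]^{\vir}$ with $r=d-3$.

Virtual pull-back commutes with $\sigma^!$. Over $\sigma$ it is the virtual pull-back from stable maps to $\PP$ to stable maps to $X$. By its functoriality \cite{Mano}, $\sigma^![\fK]^{\vir}$ is the usual virtual class.

By Proposition \ref{prop:dim}(i), $\HC_*[\fK]^{\vir}$ is a combination of components of the loci $[k]\mathsf{R}$. Let $f$ be a map of degree $k$ onto an ordinary rational curve $C$. By (\ref{linear}) and Lemma \ref{lem:local}(i), the tangent space to $\fK$ at $f$ has dimension
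\[
\rk N+(d-3)+\dim\overline{M}_{0,0}(\PP^1,k).
\]
This is the dimension of the family of covers of nearby ordinary curves. So $\fK$ is smooth at $f$, and is a bundle over $\mathsf{R}$ with fibre $\overline{M}_{0,0}(\PP^1,k)$. On a fibre, the obstruction bundle has the same $K$-class as the bundle with fibres $H^1(\Sigma,f^*\oO(-1)^2)$. Its Euler number is $k^{-3}$ by the Aspinwall-Morrison formula \cite{Man}. Applying $\sigma^!$ gives the second identity.

Finally, $[k]^*\tau(\gamma)=k\tau(\gamma)$. Comparing with (\ref{def:GV}) gives $n_{0,\beta}(\gamma_1,\ldots,\gamma_l)=\int_{R_\beta}\prod_i\tau(\gamma_i)$.
\end{proof}

\section{Wall-crossing formula}
Let $\fP_n$ denote the thickening of the space of $Z_t$-stable pairs with $\chi=n$, in any degree at most $b$. An irreducible component of $\fP_n$ contributes to our invariants only if it is generically finite over its image in $\fC$. We then call it \emph{finite}.

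\subsection{Pairs on ordinary rational curves}
\begin{lem}\label{lem:rational}
Let $C$ be ordinary rational, and let $(F,s)$ be a stable pair supported on $C$. Suppose that either
\begin{enumerate}
\item[(i)] $\chi(F)=1$, or
\item[(ii)] $C$ is a connected component of the support of a general point of a finite component $W\subset\fP_n$, and $(F,s)$ is the summand on $C$.
\end{enumerate}
Then $(F,s)=(\oO_C,1)$.
\end{lem}
\begin{proof}
(i) Each $\oO_Y/I_C^j$ is an iterated extension of sheaves $\oO_C(e)$ with $e\geqslant0$. So a quotient of multiplicity $k$ has $\chi\geqslant k$. The claim follows from (\ref{chi}).

(ii) By (\ref{linear}), $Y$ is the completion of $Y_3\times\mathbb{A}^{d-3}$, where $Y_3=\operatorname{Tot}(\oO(-1)^2)$. By Lemma \ref{lem:local}(i), a deformation of $(F,s)$ on $Y$ over $\mathbb{C}[[u]]$ gives an arc in $\fP_n$. This arc lies in $W$, since our point is general. Hence the support cannot split into several curves, and the deformation is trivial if the cycle is constant. In particular, $(F,s)$ is fixed by every connected algebraic group acting on $(Y,C)$.

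Let $x$ be a coordinate of $\mathbb{A}^{d-3}$, which exists as $d\geqslant4$. The pair is equivariant for the scaling of $x$. So $F=\bigoplus F_i$, where $x$ maps $F_i$ to $F_{i+1}$ and the other coordinates preserve each $F_i$. Let $h$ act on $F_i$ by $i$, and deform $F$ by letting $x$ act as $x+uh$. The support splits unless only one $F_i$ is non-zero. Therefore $xF=0$.

For any function $f$ on $Y_3$ vanishing on $C$, invariance under $x\mapsto x+\lambda f$ now gives $fF=0$. So $F$ is a vector bundle on $C$. It is indecomposable, since otherwise letting $x$ act as $u$ times an idempotent would split the support. Thus $F$ is a line bundle with a non-zero section whose divisor is $\mathrm{SL}_2$-invariant. Hence $F=\oO_C$.
\end{proof}

The pair $(\oO_C,1)$ is stable if and only if $C$ has degree greater than $1/t$. In these degrees, let $\fR\subset\fP_1$ be the closure of the locus of such pairs. It is birational to $\mathsf{R}$, and its points have connected support.

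Let $\fT$ be a tuple space for $k$ copies of $\fR$ and one space $\fP_{n-k}$. Let $\fT^\circ$ be the open subset where the first $k$ entries are ordinary rational curves and all $k+1$ supports are disjoint. It has two properties.
\begin{enumerate}
\item[(a)] Direct sum is an \'etale map $\fT^\circ\to\fP_n$, because a decomposition with disjoint supports deforms uniquely.
\item[(b)] The projection $\fT^\circ\to\fP_{n-k}$ is smooth and raises $r$ by $k(d-3)$. This follows from Lemma \ref{lem:local}(i), the vanishing of $H^1(N_C)$, and the smoothness of restriction of covers.
\end{enumerate}

\subsection{Proof of the formula}
\begin{thm}\label{thm:wcf}
The identity (\ref{main}) holds for every CY manifold of dimension $d\geqslant4$.
\end{thm}
\begin{proof}
We integrate separately over each curve class on $X$. Call a component of $\fP_0$ \emph{essential} if it is finite, has $r=0$, and its general support has no ordinary rational connected component. Let $\zeta$ be the sum of the essential components, with their multiplicities in $[\fP_0]$.

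\emph{Step 1.} Let $W\subset\fP_n$ be a component with $r(W)=n(d-3)$ and $\int_{\sigma^![W]}\tau(\gamma)^n\neq0$. Then $W$ is finite. Let $k$ be the number of ordinary rational connected components of its general support. By Corollary \ref{cor:vanish}(i), $k\geqslant n$.

By Lemma \ref{lem:rational}(ii) and (a), $W$ is dominated by a component of $\fT^\circ$. By (b), this lies over a component $W_0\subset\fP_{n-k}$ with $r(W_0)=(n-k)(d-3)$, and $W_0$ has the same multiplicity as $W$. Lemma \ref{lem:vanish} gives $r(W_0)\geqslant0$, so $k=n$. The component $W_0$ is finite because $W$ is. Hence $W_0$ is essential.

For $n=0$, this shows that $\sigma^!\zeta$ has degree $P^t_{0,\beta}$ in class $\beta$. In general, take $k=n$, and let $\xi$ be the closure in $\fT$ of the flat pull-back of $\zeta$ to $\fT^\circ$, summed over all distributions of the degree. The only ambiguity in writing a general pair as a point of $\xi$ is the order of its $n$ rational curves. Therefore
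\begin{align}\label{step1}
P^t_{n,\beta}(\gamma)=\frac1{n!}\int_{\sigma^!\xi}\tau(\gamma)^n\quad\text{in class }\beta .
\end{align}

\emph{Step 2.} By (b), the pull-back along $\rho$ has no excess on $\fT^\circ$. So
\[
\rho^!([\fR]^{\times n}\times\zeta)=\xi+\eta,
\]
where $\eta$ is a cycle on $\fT\setminus\fT^\circ$ lying over the support of $\zeta$. We claim that $\int_{\sigma^![V]}\tau(\gamma)^n=0$ for each component $V$ of $\eta$.

Suppose not. By Lemma \ref{lem:vanish}, $V$ dominates a component of $\zeta$. So the support of its general last entry has no ordinary rational connected component. By Corollary \ref{cor:vanish}(i), the total support has $n$ ordinary rational connected components. None of these can meet the support of the last entry. Each of them therefore carries one of the first $n$ entries, and exactly one, as these entries have connected support. By Lemma \ref{lem:rational}(i), the first $n$ entries are then the structure sheaves of these curves. So $V$ meets $\fT^\circ$, a contradiction.

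\emph{Step 3.} By (\ref{step1}), Step 2 and (\ref{product}),
\[
P^t_{n,\beta}(\gamma)=\frac1{n!}\int_{(\sigma^![\fR])^{\times n}\times\sigma^!\zeta}(\tau_1+\cdots+\tau_n+\tau_0)^n\quad\text{in class }\beta,
\]
where $\tau_i$ is the insertion from the corresponding factor. For dimension reasons, only the term $n!\,\tau_1\cdots\tau_n$ survives. By Theorem \ref{thm:g0}, its $i$-th factor gives $n_{0,\beta_i}(\gamma)$, where $\omega\cdot\beta_i>1/t$. This is (\ref{main}).
\end{proof}

\section{Genus one formula}\label{sec:g1}
Let $\fE\subset\fP_0$ be the closure of the locus of pairs $(\oO_E,1)$, with $E$ smooth and connected of genus one. By the proof of Proposition \ref{prop:dim}, this locus is smooth with $r=0$, and its very general points are ordinary. Let $e_\beta\in\mathbb{Z}$ be the degree of $\sigma^![\fE]$ in class $\beta$. It does not depend on $t$, since the image of $[\fE]$ in $\fC$ does not.

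For example, let $X=X'\times E$ with $X'$ CY and $E$ an elliptic curve, and let $\beta=[E]$. The moduli space is $X'$, with obstruction bundle $T_{X'}$. So Theorem \ref{thm:vir}(iii) gives $e_\beta=\chi(X')$.

\subsection{Pairs on ordinary elliptic curves and on trees}
\begin{lem}\label{lem:elliptic}
\begin{enumerate}
\item[(i)] A stable pair supported on an ordinary elliptic curve $E\subset Y$ has $\chi\geqslant0$. There are exactly $p_{d-1}(k)$ such pairs with $\chi=0$ and cycle $kE$, and they have no first order deformations on $Y$.
\item[(ii)] A non-zero stable pair supported on a tree as in Proposition \ref{prop:dim}(iii) has $\chi\geqslant1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By (\ref{linear}), as an $\oO_E$-module $\oO_Y/I_E^j$ is a direct sum of pairwise non-isomorphic line bundles of degree zero. They are indexed by the monomials in $d-1$ variables. Every quotient has $\chi\geqslant0$, with equality exactly when the kernel is a sum of some of these line bundles. Such a kernel is an ideal if and only if its monomials span an ideal.

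By (\ref{chi}), every stable pair has $\chi\geqslant0$, and those with $\chi=0$ are such quotients $\oO_Y/I$. Conversely these quotients are stable, since they are semistable of slope zero. Finally $\operatorname{Hom}(I,\oO_Y/I)=0$, because the two sides have no line bundle in common.

(ii) On each component of the tree $C$, the bundle $\operatorname{Sym}^jN_C^\vee$ is a sum of line bundles of non-negative degree. So its $H^1$ on $C$ vanishes, and $H^1(\oO_Y/I_C^j)=0$ for all $j$. Hence $\chi(\operatorname{Im}s)=h^0(\operatorname{Im}s)\geqslant1$, and (\ref{chi}) applies.
\end{proof}

\subsection{Proof of the product formula}
\begin{thm}\label{thm:g1}
For $d=4,5$, we have $\sum_\beta P^t_{0,\beta}q^\beta=\prod_{\beta>0}M_{d-1}(q^\beta)^{e_\beta}$.
\end{thm}
\begin{proof}
In a tuple space for $l$ copies of $\fE$, consider the tuples of smooth elliptic curves with $H^0(N_E)=0$ which are pairwise equal or disjoint. In the local description of Lemma \ref{lem:local}, this locus is \'etale over $B$. So it is smooth with $r=0$, and its very general points consist of ordinary curves.

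Let $\Delta$ be the closure of the part where the curves are pairwise disjoint. Let $A(\beta_1,\ldots,\beta_l)$ be the degree of $\sigma^![\Delta]$ in the classes $(\beta_1,\ldots,\beta_l)$. This number does not change if a larger envelope is used, since restriction of covers is smooth.

\emph{Step 1.} The components of the above locus occur in $\rho^![\fE^l]$ with multiplicity one. Let $V$ be any subvariety in a cycle representing this class for which $\sigma^![V]$ has non-zero degree in some class. By Lemma \ref{lem:vanish}, $V$ dominates a component of each factor, so its general entries are smooth elliptic curves. By Corollary \ref{cor:vanish}(ii), they are ordinary, and pairwise equal or disjoint. So $V$ is one of these components.

By (\ref{product}), $e_{\beta_1}\cdots e_{\beta_l}$ is therefore a sum of numbers $A$. The sum runs over the partitions of $\{1,\ldots,l\}$ such that $\beta_i$ is constant on each block, with one argument of $A$ for each block. The same recursion counts tuples of distinct elements of finite sets. Hence
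\begin{align}\label{falling}
A(\beta_1,\ldots,\beta_l)=\prod_\beta e_\beta(e_\beta-1)\cdots(e_\beta-l_\beta+1),\qquad l_\beta=\#\{i:\beta_i=\beta\}.
\end{align}

\emph{Step 2.} Let $V\subset\fC$ be a component of $\HC_*[\fP_0]$ with $r(V)=0$ for which $\sigma^![V]$ has non-zero degree in some class. By Corollary \ref{cor:vanish}(ii), each connected component of its very general support is ordinary elliptic or a tree. The total Euler characteristic is zero. So Lemma \ref{lem:elliptic} excludes trees, and forces $\chi=0$ on each elliptic curve.

Conversely, let $r(V)=0$, and let the very general cycle of $V$ be $\sum k_iE_i$ with $E_i$ disjoint and ordinary elliptic. By Lemma \ref{lem:elliptic}, the fibre of $\fP_0$ over this cycle has $\prod p_{d-1}(k_i)$ points, and $\fP_0$ is unramified over $B$ at each of them. As the cycle is very general, each point lies on a subvariety dominating $V$, which has dimension at least $\dim B$. So $\fP_0$ is \'etale over $B$ at these points. The coefficient of $V$ in $\HC_*[\fP_0]$ is thus $\prod p_{d-1}(k_i)$.

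Such varieties $V$ are exactly the images of the components of $\Delta$ under the maps $(E_i)\mapsto\sum k_iE_i$. Accounting for the order of the curves, we obtain
\[
\sum_\beta P^t_{0,\beta}q^\beta=\sum_{l\geqslant0}\frac1{l!}\sum_{\beta_1,\ldots,\beta_l}A(\beta_1,\ldots,\beta_l)\prod_{i=1}^l\big(M_{d-1}(q^{\beta_i})-1\big).
\]
The theorem follows from (\ref{falling}) and the binomial formula.
\end{proof}

\end{document}
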